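\documentclass[10pt,a4paper]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\HS}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cs}{\mathbin{\#}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{The LMO invariant and the Johnson filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every integral homology sphere has a Heegaard gluing map in the fourth term of the Johnson filtration, but not always in the fifth.
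We determine, for all $k$ and up to a finite ambiguity, which homology spheres come from the $k$th term: their LMO invariant is the exponential of the Casson invariant in degrees less than $k$, and there is no other rational constraint.
In particular, the resulting filtration of homology spheres never stabilizes. The Casson invariant takes every even value on each of its terms.
We also show, over the integers, that twisting any $3$-manifold by a deep enough element of the Johnson filtration amounts to a connected sum, up to $Y_m$-equivalence.
The first result uses a recent injectivity theorem of Naef and Willwacher; the second does not.
\end{abstract}

\maketitle

\section{Introduction}

Integral homology spheres can be approached from two different sides.
Each of them is obtained by cutting $S^3$ along a Heegaard surface and regluing by an element of the Torelli group, so the algebraic structure of this group ought to be visible in their topology.
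Quantum topology, for its part, attaches to them a wealth of invariants, whose perturbative expansions are gathered in the invariant of T. Le, J. Murakami and T. Ohtsuki.
A first link between the two was found by S. Morita, who analysed the Casson invariant as a function on the Torelli group \cite{Mo1,Mo2}.
In this paper we compare the whole LMO invariant with the whole Johnson filtration.

The \textit{Johnson filtration} $J_g(1)\supset J_g(2)\supset\cdots$ of the mapping class group of a genus $g$ surface records its action on the nilpotent quotients of the fundamental group. Its first term is the Torelli group.
Let $\HS$ be the set of oriented integral homology spheres, and let $\HS(k)\subset\HS$ consist of those obtained by regluing a Heegaard splitting of $S^3$, of some genus $g$, by an element of $J_g(k)$.
The problem of describing $\HS(k)$ goes back to Morita, who proved that $\HS(2)=\HS$ \cite{Mo1}.
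W. Pitsch showed that $\HS(3)=\HS$ \cite{Pi}, see also the work of G. Massuyeau and J.-B. Meilhan \cite{MM}, and Q. Faes showed that $\HS(4)=\HS$ \cite{Fa}.
The first obstruction was found by Pitsch and R. Riba \cite{PR}: the Casson invariant $\lambda$ and the second Ohtsuki invariant $\lambda_2$ satisfy
\begin{equation}\label{eq:PR}
\lambda_2=18\lambda^2-3\lambda \quad\text{on } \HS(5),
\end{equation}
which excludes the Poincar\'e sphere.
As far as we know, no further obstruction has been given for any $k$, and it was not known whether the sequence $\HS(k)$ stabilizes.

The \textit{LMO invariant} $Z(M)$ of a homology sphere $M$ is a series of trivalent Jacobi diagrams \cite{LMO}. We grade diagrams by their number of vertices, so that
$Z(M)=1+\frac12\lambda(M)\,\theta+(\text{terms of degree}\ge4)$, where $\theta$ is the theta graph.
This invariant classifies homology spheres rationally up to the $Y_k$-equivalences of M. Goussarov and K. Habiro, which are defined by the lower central series of the Torelli group \cite{Le,Ha1,GGP}.
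The Johnson filtration defines in the same way a coarser relation, the \textit{$J_k$-equivalence}, and $\HS(k)$ is the class of $S^3$; see Section \ref{2}.
Our first main result says that, rationally, the two relations differ by the Casson invariant alone.

\begin{thm}[Theorem \ref{th:rat}]
Let $k\ge3$. If $M\in\HS(k)$, then
\begin{equation}\label{eq:main}
Z(M)\equiv\exp\Big(\frac{\lambda(M)}{2}\,\theta\Big)\quad\text{modulo diagrams of degree}\ge k .
\end{equation}
Every even integer occurs as $\lambda(M)$ for some $M\in\HS(k)$.
Conversely, there is an integer $r\ge1$, depending only on $k$, such that if $M$ satisfies \eqref{eq:main}, then the connected sum of $r$ copies of $M$ lies in $\HS(k)$.
\end{thm}

\noindent
That $\lambda$ does not vanish identically on any $\HS(k)$ follows from the work of R. Hain \cite{Hain1,Hain2}; see \cite{PR}.
Write $\A_d$ for the space of connected trivalent Jacobi diagrams of degree $d$.

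\begin{cor}[Corollary \ref{cor:group}]
For $k\ge3$, the $J_k$-equivalence classes of homology spheres form a finitely generated abelian group $\HS/J_k$, and
$$(\HS/J_k)\otimes\Q\;\cong\bigoplus_{4\le d<k}\A_d .$$
In particular, $\HS(k+1)\ne\HS(k)$ for every even $k\ge4$.
\end{cor}

For the Ohtsuki series $1+\sum_{n\ge1}\lambda_n(M)(q-1)^n$ we obtain the following, of which \eqref{eq:PR} is the case $k=5$, $n=2$.

\begin{cor}[Corollary \ref{cor:ohtsuki}]
If $M\in\HS(k)$, then $\lambda_n(M)=\binom{6\lambda(M)}{n}$ whenever $2n<k$.
\end{cor}

The proof of Theorem \ref{th:rat} has two halves.
The first shows that the logarithm of the LMO invariant, truncated below degree $k$, maps $\HS(k)$ into a line.
This is where we use the theorem of F. Naef and T. Willwacher \cite{NW} that the Johnson homomorphism is stably injective on the Torelli Lie algebra outside weight $2$.
That theorem does not say which line occurs. A priori it could be spanned by $\theta$ plus terms of higher degree.
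The second half identifies the line. We construct elements of the Torelli group that are congruent to the identity modulo arbitrarily high powers of Dehn twists, but whose surgery presentations differ in signature from that of the identity.
The mechanism is the one behind P. Deligne's non-residually finite central extensions of $Sp_{2g}(\Z)$ \cite{De}.

Our second main result holds over the integers and applies to all $3$-manifolds.
Denote by $\M_g$ the mapping class group, by $\I_g$ the Torelli group, and by $M_f$ the homology sphere defined by $f\in\I_g$.

\begin{thm}[Theorem \ref{th:int}]
Let $m\ge2$, $g\ge2$ and $k\ge23m$.
Then $[J_g(k),\M_g]$ is contained in the $m$th term of the lower central series of $\I_{g+1}$.
Consequently, twisting a compact oriented $3$-manifold $N$ by $f\in J_g(k)$, along any embedded surface, gives a manifold $Y_m$-equivalent to $N\cs M_f$, and $M_f\cs(-M_f)$ is $Y_m$-equivalent to $S^3$.
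\end{thm}

\noindent
A rational centrality statement of this kind was proved, in a stable range, by A. Kupers and O. Randal-Williams \cite{KRW}.
Our proof is independent of \cite{KRW,NW}. It follows the pattern of the centrality proofs for congruence kernels, as in \cite{Ra}: one checks commutation with a few nilpotent subgroups that generate enough of the group.

\begin{cor}[Corollary \ref{cor:inter}]
The following are equivalent.
\begin{itemize}
\item[(a)] $S^3$ is the only homology sphere lying in $\HS(k)$ for all $k$.
\item[(b)] $S^3$ is the only homology sphere $Y_m$-equivalent to $S^3$ for all $m$.
\end{itemize}
\end{cor}

Two questions are left open.
We do not decide whether (a) and (b) hold.
Nor do we compute the finite torsion subgroup of $\HS/J_k$; in particular, we do not know whether $\lambda$ takes odd values on $\HS(k)$ for all $k$.

Here is the plan of the paper.
Section \ref{2} reviews the Johnson filtration and the equivalence relations it defines, and Section \ref{3} the facts we need about the LMO invariant.
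The main results are stated, and their corollaries derived, in Section \ref{4}.
Sections \ref{5} and \ref{6} prove the rational and the integral theorem respectively.
The signature construction used in Section \ref{5} is carried out in Section \ref{7}.

\section{The Johnson filtration}\label{2}

We write $\Gamma_1G=G$ and $\Gamma_{k+1}G=[G,\Gamma_kG]$ for the lower central series of a group $G$.
Our general reference for mapping class groups is \cite{FM}.

\subsection{Mapping class groups}\label{sec:mcg}

Let $\Sigma_g$ be a compact connected oriented surface of genus $g$ with one boundary component, let $\pi$ be its fundamental group based on the boundary, and let $\omega$ be the intersection form on $H_1(\Sigma_g;\Z)$.
The mapping class group $\M_g$ consists of the isotopy classes of diffeomorphisms fixing the boundary pointwise. It is perfect for $g\ge3$.
We choose the handedness of the Dehn twist $t_c$ so that it acts on homology by $v\mapsto v+\omega(c,v)c$.

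The subgroup $J_g(k)$ is the kernel of the action of $\M_g$ on $\pi/\Gamma_{k+1}\pi$, and $\I_g=J_g(1)$.
One has $\Gamma_k\I_g\subset J_g(k)$.
The inclusion $\Sigma_g\subset\Sigma_{g+1}$ sends $J_g(k)$ into $J_{g+1}(k)$, and we keep the same name for a mapping class and its extension by the identity.

Let $\mathfrak i$ be the augmentation ideal of $\Z[\pi]$, and let $E=\Z[\pi]/\mathfrak i^{k+1}$, a free abelian group of finite rank. By Magnus' theorem, the representation
\begin{equation}\label{eq:rho}
\rho\colon\M_g\to GL(E)
\end{equation}
has kernel $J_g(k)$. The group $\rho(\I_g)$ is unipotent.

\begin{theorem}[Johnson \cite{Jo1,Jo3}]\label{th:johnson}
Let $g\ge3$ and $H=H_1(\Sigma_g;\Z)$. The group $\I_g$ is finitely generated, and its abelianization has a filtration by $\M_g$-submodules with successive quotients $\Lambda^3H$, $\Lambda^2(H/2H)$, $H/2H$ and $\Z/2$.
\end{theorem}

\subsection{Comparison with the lower central series}

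The inclusions $\Gamma_w\I_g\subset J_g(w)$ induce linear maps
$$c_w\colon(\Gamma_w\I_g/\Gamma_{w+1}\I_g)\otimes\Q\longrightarrow(J_g(w)/J_g(w+1))\otimes\Q .$$

\begin{theorem}\label{th:NW}
Let $w\ge1$ and $g\ge3w$. Then $c_w$ is injective if $w\neq2$, and the kernel of $c_2$ has dimension one.
\end{theorem}

The case $w=1$ is Johnson's \cite{Jo3}, and the case $w=2$ is due to Hain and Morita \cite{Hain2,Mo1,Mo2}.
Kupers and Randal-Williams showed that the stable kernel is central \cite{KRW}.
Its vanishing for $w\ge3$ is \cite[Cor.~7]{NW}, which builds on \cite{FNW} and is phrased there in terms of graded Lie algebras.
See \cite{Ku} for a survey.

\subsection{Twisting along a surface}\label{sec:twist}

Let $N$ be a compact oriented $3$-manifold, $j$ an embedding of $\Sigma_g$ in its interior, and $f\in\M_g$.
The \emph{twist} $N_{(j,f)}$ is obtained by cutting $N$ along the surface, and gluing each point $x$ of the positive side to the point $f(x)$ of the negative side.

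Write $S^3=A\cup B$ for the standard Heegaard splitting of genus $g$, with $A$ on the negative side, and identify $\Sigma_g$ with the complement of a disk in the Heegaard surface, compatibly with stabilization.
The corresponding twist of $S^3$ is denoted by $M_f$. It is a homology sphere if $f\in\I_g$.
It does not change if $f$ is multiplied on the left by a class that extends over $A$, or on the right by one that extends over $B$.

Three elementary properties will be used.
\begin{itemize}
\item[(T1)] Twisting by $f_1\cdots f_n$ is the same as twisting by $f_1,\dots,f_n$ along parallel copies of the surface, ordered from the negative to the positive side.
\item[(T2)] Reversing the orientation of $N$ exchanges the two sides, so that $-(N_{(j,f)})=(-N)_{(j,f^{-1})}$.
\item[(T3)] The embedding $j$ extends to any larger genus by adding standard handles in a small ball. For $f\in\M_g$, let $f'\in\M_{2g}$ be the copy of $f$ on the last $g$ handles. Then $f'$ is conjugate to $f$ in $\M_{2g}$, and $N_{(j,hf')}=N_{(j,h)}\cs M_f$ for all $h\in\M_g$.
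\end{itemize}

Two manifolds are \emph{$Y_k$-equivalent} (resp.\ \emph{$J_k$-equivalent}) if one is a twist of the other by an element of $\Gamma_k\I_g$ (resp.\ of $J_g(k)$), for some $g$ and some $j$.
Both are equivalence relations, and the first implies the second.
The first agrees with the relation defined by claspers, and the $J_k$-class of $S^3$ is
$$\HS(k)=\{M_f\mid g\ge1,\ f\in J_g(k)\}.$$
For these facts, see \cite{Ha1,Ma} and \cite[Sec.~2]{MM}.

An invariant $F$ of $3$-manifolds, with values in an abelian group, is of \emph{finite type of degree less than $k$} if, given $k$ disjoint surfaces in a manifold, each carrying an element of its Torelli group, the alternating sum of the values of $F$ on the $2^k$ partial twists is zero \cite{Ha1,GGP,Ma}.

\begin{lemma}\label{lem:poly}
Let $F$ be of finite type of degree less than $k$. For any $N$ and $j$, the linear extension of $h\mapsto F(N_{(j,h)})$ to $\Z[\I_g]$ vanishes on the $k$th power of the augmentation ideal.
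\end{lemma}

\begin{proof}
This power is spanned by the products $(f_1-1)\cdots(f_k-1)$ with $f_i\in\I_g$. By (T1), the value on such a product is, up to sign, one of the alternating sums above.
\end{proof}

\section{The LMO invariant}\label{3}

\subsection{Jacobi diagrams and universality}

Let $\A_d$ be the $\Q$-vector space spanned by connected trivalent graphs with $d$ vertices, each vertex being cyclically oriented, modulo the AS and IHX relations.
It is zero for odd $d$.
It is nonzero for even $d\ge2$, since the $sl_2$ weight system does not vanish on a necklace of bubbles.
The space $\A_2$ is spanned by $\theta$.
For $M\in\HS$, the series $\log Z(M)$ lies in $\prod_d\A_d$. For $k\ge3$ we set
$$V_k=\bigoplus_{2\le d<k}\A_d,$$
and write $z_k(M)\in V_k$ for the truncation of $\log Z(M)$. We need the following facts \cite{LMO,Le,Ha1,GGP}.
\begin{itemize}
\item[(L1)] The invariant $z_k$ is additive under connected sum and of finite type of degree less than $k$. Its component in $\A_2$ is $\frac12\lambda(M)\theta$.
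\item[(L2)] Under connected sum, $\HS/Y_k$ is a finitely generated abelian group, and $z_k$ induces an isomorphism $(\HS/Y_k)\otimes\Q\to V_k$.
\end{itemize}
The monoid $\HS/J_k$ is a quotient of the group $\HS/Y_k$, hence is itself a finitely generated abelian group. It follows that $\HS(k)/Y_k$ is a subgroup of $\HS/Y_k$, and that $z_k(\HS(k))$ is a subgroup of the lattice $z_k(\HS)$.

\subsection{Dependence on the framing}

Let $L$ be an oriented link in $S^3$ with $r$ components. For $\nu\in\Z^r$, let $\Lambda(\nu)$ be the linking matrix of $L$ with framings $\nu$, and let $S^3_{L,\nu}$ be the result of surgery.

\begin{lemma}\label{lem:framing}
There is a polynomial map $R$ with rational coefficients and values in $V_k$, depending only on $L$ and $k$, such that
$$z_k(S^3_{L,\nu})=R\big(\nu,\Lambda(\nu)^{-1}\big)\pm\frac{\sign\Lambda(\nu)}{16}\,\theta$$
whenever $\Lambda(\nu)$ is unimodular. The sign depends only on conventions.
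\end{lemma}

\begin{proof}
We use the {\AA}rhus integral \cite{BGRT}.
Choose a string link with closure $L$.
Its normalized Kontsevich integral with framings $\nu$, written in terms of Jacobi diagrams with labelled legs, has the form
$$\exp\Big(\frac12\sum_{i,j}\Lambda(\nu)_{ij}\,s_{ij}\Big)\sqcup Y(\nu),$$
where $s_{ij}$ is the strut with labels $i,j$ and $Y(\nu)$ has no struts.
Then
\begin{equation}\label{eq:aarhus}
Z(S^3_{L,\nu})=a_+^{-\sigma_+}a_-^{-\sigma_-}\Big\langle\exp\Big(-\frac12\sum_{i,j}(\Lambda(\nu)^{-1})_{ij}\,s_{ij}\Big),\,Y(\nu)\Big\rangle .
\end{equation}
Here the bracket glues all legs with matching labels, $\sigma_\pm$ are the numbers of positive and negative eigenvalues of $\Lambda(\nu)$, and $a_\pm$ is the value of the bracket for the $\pm1$-framed unknot.

A change of framing multiplies the Kontsevich integral by the exponential of a multiple of an isolated chord. Hence every coefficient of $Y(\nu)$ is a polynomial in $\nu$.
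Only finitely many strutless diagrams have fewer than $k$ trivalent vertices. So in degrees less than $k$, the bracket and its logarithm are polynomials in $\nu$ and the entries of $\Lambda(\nu)^{-1}$.

Finally, D. Bar-Natan and R. Lawrence showed that $a_\pm=b\exp(\mp\theta/16)$ for a single invertible series $b$ \cite{BL}.
As $\sigma_++\sigma_-=r$ does not depend on $\nu$, the lemma follows by taking logarithms in \eqref{eq:aarhus}.
\end{proof}

\section{The Johnson filtration and the LMO invariant}\label{4}

We now state our results precisely.

\subsection{The rational classification}

Let $e_k$ be the exponent of the torsion subgroup of $\HS/Y_k$.

\begin{theorem}\label{th:rat}
Let $k\ge3$.
\begin{itemize}
\item[(i)] If $M\in\HS(k)$, then $z_k(M)=\frac12\lambda(M)\theta$.
\item[(ii)] Every even integer is the Casson invariant of some $M\in\HS(k)$.
\item[(iii)] If $M\in\HS$ and $z_k(M)=\frac12\lambda(M)\theta$, then the connected sum of $2e_k$ copies of $M$ lies in $\HS(k)$.
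\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:group}
For $k\ge3$, the map $z_k$ induces an isomorphism $(\HS/J_k)\otimes\Q\cong V_k/\Q\theta$.
The kernel of $\HS/J_{k+1}\to\HS/J_k$ has rank $\dim\A_k$. It is thus finite for odd $k$ and infinite for even $k$.
\end{corollary}

\begin{proof}
The group $\HS/J_k$ is the quotient of $\HS/Y_k$ by $\HS(k)/Y_k$.
By (i) and (ii), the image of this subgroup in $V_k$ spans $\Q\theta$. Now apply (L2).
\end{proof}

We normalize the Ohtsuki series $\tau(M)=1+\sum_{n\ge1}\lambda_n(M)(q-1)^n$ so that $\lambda_1=6\lambda$ \cite{Mu}, and the $SU(2)$ Witten--Reshetikhin--Turaev invariants $\tau_\zeta$ as in \cite{Ha2}.

\begin{corollary}\label{cor:ohtsuki}
If $M\in\HS(k)$, then $\lambda_n(M)=\binom{6\lambda(M)}{n}$ for $2n<k$.
If $M\in\HS(k)$ for all $k$, then $\tau_\zeta(M)=\zeta^{6\lambda(M)}$ for every root of unity $\zeta$.
\end{corollary}

\begin{proof}
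By \cite{Oh}, the series $\tau(M)$ is the image of $Z(M)$ under an algebra homomorphism that sends a diagram of degree $2n$ to a multiple of $\hbar^n$, where $q=e^\hbar$.
By (i), the coefficient of $\hbar^n$ in $\log\tau(M)$ vanishes for $4\le2n<k$. The coefficient of $\hbar$ is $6\lambda(M)$.
So $\tau(M)$ agrees with $q^{6\lambda(M)}$ in the stated range.

If $M$ lies in every $\HS(k)$, then $\tau(M)=q^{6\lambda(M)}$.
Habiro's unified invariant is determined by its Taylor expansion $\tau(M)$, and specializes to $\tau_\zeta(M)$ at $q=\zeta$ \cite{Ha2}. This gives the second claim.
\end{proof}

\subsection{The integral statement}

\begin{theorem}\label{th:int}
Let $m\ge2$, $g\ge2$ and $k\ge23m$, and let $f\in J_g(k)$.
\begin{itemize}
\item[(i)] For every $h\in\M_g$, we have $[h,f]\in\Gamma_m\I_{g+1}$.
\item[(ii)] For every $N$ and $j$, the manifold $N_{(j,f)}$ is $Y_m$-equivalent to $N\cs M_f$.
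\item[(iii)] The manifold $M_f\cs(-M_f)$ is $Y_m$-equivalent to $S^3$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:inter}
We have $\bigcap_k\HS(k)=\{S^3\}$ if and only if $S^3$ is the only homology sphere that is $Y_m$-equivalent to $S^3$ for all $m$.
\end{corollary}

\begin{proof}
A homology sphere that is $Y_m$-equivalent to $S^3$ lies in $\HS(m)$, which gives one implication.
For the other, let $M\in\bigcap_k\HS(k)$. By (iii), $M\cs(-M)$ is $Y_m$-equivalent to $S^3$ for all $m$. It is then $S^3$ by hypothesis, and so $M=S^3$ by uniqueness of prime decompositions.
\end{proof}

\begin{remark}
Reversing the orientation multiplies the degree $d$ part of $\log Z$ by $(-1)^{d/2}$ \cite{LMO}.
So (iii) shows that this part vanishes on $\HS(23d+23)$ when $d$ is divisible by $4$.
By (L2), it does not vanish on the homology spheres $Y_d$-equivalent to $S^3$, which lie in $\HS(d)$.
This gives a second proof that the sequence $\HS(k)$ does not stabilize, which does not use Theorem \ref{th:NW}.
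\end{remark}

\section{Proof of Theorem \ref{th:rat}: the rational case}\label{5}

Fix $k\ge3$. The theorem is deduced from two propositions.
The first one includes a rational version of Theorem \ref{th:int}\,(ii) in the range of degrees less than $k$.

\begin{proposition}\label{prop:line}
Let $f\in J_g(k)$ and $h\in\I_g$.
If $F$ is a $\Q$-valued finite type invariant of degree less than $k$, then $F(N_{(j,hf)})=F(N_{(j,h)}\cs M_f)$ for all $N$ and $j$. In particular,
\begin{equation}\label{eq:add}
z_k(M_{hf})=z_k(M_h)+z_k(M_f).
\end{equation}
Moreover, $z_k(\HS(k))$ spans a subspace of $V_k$ of dimension at most one.
\end{proposition}

The second one concerns the representation \eqref{eq:rho} in genus $4$.

\begin{proposition}\label{prop:cong}
Let $r\ge1$ be an integer and let $C\subset V_k$ be a lattice of full rank. There is $f\in\I_4$ such that $\rho(f)\equiv1\pmod r$ and $z_k(M_f)\in\pm\theta+C$.
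\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:rat} assuming Propositions \ref{prop:line} and \ref{prop:cong}]
Set $P=z_k(\HS)+\Z\theta$, a lattice of full rank in $V_k$, and $P_0=z_k(\HS(k))$, a subgroup of $P$. We claim that $\theta\in P_0$.

Suppose not. Since $P/P_0$ is a finitely generated abelian group, there is $s\ge1$ such that $\theta\notin P_0+sP$. Consider the map
$$\Phi\colon\I_4\to P/(P_0+sP),\qquad h\mapsto z_k(M_h).$$
By \eqref{eq:add}, it factors through $G=\I_4/J_4(k)=\rho(\I_4)$.
By Lemma \ref{lem:poly}, it extends linearly to the ring $(\Z/s)[G]/\mathfrak a^k$, where $\mathfrak a$ is the augmentation ideal.
This ring is finite, because $G$ is finitely generated.
The elements of $G$ that map to $1$ in it thus form a subgroup $G_0$ of finite index, and $\Phi$ vanishes on $G_0$ since $\Phi(1)=0$.

A unipotent subgroup of $GL_n(\Z)$ has the congruence subgroup property, as does any solvable subgroup; see \cite{Fo} or \cite[Ch.~4]{Se}.
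So there is $r\ge1$ such that every element of $G$ congruent to $1$ modulo $r$ lies in $G_0$.
Apply Proposition \ref{prop:cong} with this $r$ and with $C=sP$.
The resulting element $f$ satisfies both $z_k(M_f)\in P_0+sP$ and $z_k(M_f)\in\pm\theta+sP$. This contradicts the choice of $s$, and proves the claim.

By Proposition \ref{prop:line} we now have $\Z\theta\subset P_0\subset\Q\theta$. Together with (L1), this gives (i) and (ii).

For (iii), we have $z_k(M\cs M)=\lambda(M)\theta\in P_0$, so $z_k(M\cs M)=z_k(M')$ for some $M'\in\HS(k)$.
By (L2), the classes of $M\cs M$ and $M'$ in $\HS/Y_k$ differ by a torsion element.
Hence the sum of $2e_k$ copies of $M$ is $Y_k$-equivalent to the sum of $e_k$ copies of $M'$, and therefore lies in $\HS(k)$.
\end{proof}

Proposition \ref{prop:cong} is proved in Section \ref{7}. We turn to the first proposition.

\begin{proof}[Proof of Proposition \ref{prop:line}]
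After stabilizing, we may assume that $g\ge3k$.
For $n\ge3k$, let $Q_n$ be the quotient of the nilpotent group $\I_n/\Gamma_k\I_n$ by its torsion subgroup, and let $K_n$ be the image of $J_n(k)$ in $Q_n$.

We first show that $K_n$ is cyclic. Filter $J_n(k)$ by the subgroups $J_n(k)\cap\Gamma_w\I_n$, for $1\le w\le k$.
For $w<k$, the $w$th successive quotient embeds in $\Gamma_w\I_n/\Gamma_{w+1}\I_n$, and its image in $J_n(w)/J_n(w+1)$ is zero.
By Theorem \ref{th:NW}, these quotients have total rank at most one.
So $K_n$ is a finitely generated torsion-free nilpotent group of Hirsch length at most one, that is, it is trivial or infinite cyclic.
As $\M_n$ is perfect, it acts trivially on $K_n$ by conjugation.

Next, the function $x\mapsto F(N_{(j,x)})$ on $\I_n$ factors through $Q_n$.
Indeed, by Lemma \ref{lem:poly} it factors through the image of $\I_n$ in $\Q[\I_n]/\mathfrak a^k$, where $\mathfrak a$ is the augmentation ideal, and this image is torsion-free and nilpotent of class less than $k$.

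Take $n=2g$, and let $f'$ be as in (T3). Since $f$ and $f'$ are conjugate in $\M_{2g}$, they have the same image in $K_{2g}$. Therefore
$$F(N_{(j,hf)})=F(N_{(j,hf')})=F(N_{(j,h)}\cs M_f).$$
Taking $N=S^3$ and $F=z_k$ gives \eqref{eq:add}.
In particular, $f\mapsto z_k(M_f)$ is a homomorphism on $J_g(k)$, and it factors through the cyclic group $K_g$.
Any two elements of $\HS(k)$ come from $J_g(k)$ for a common $g\ge3k$, so their images under $z_k$ are linearly dependent.
\end{proof}

\section{Proof of Theorem \ref{th:int}: the integral case}\label{6}

Write $\Sigma_{g+1}$ as the boundary connected sum of $\Sigma_g$ and a one-holed torus.
In this torus, choose simple closed curves $\alpha$ and $\beta$ meeting transversely at one point, and an arc $e$ that joins $\alpha$ to the base point of $\Sigma_g$ and is disjoint from $\beta$.
A regular neighborhood $S$ of $\Sigma_g\cup e\cup\alpha$ has genus $g$ and two boundary components, one of which is parallel to $\alpha$.
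Capping off this component with a disk gives a surface $\hat S\cong\Sigma_g$.

Let $U\subset\M_{g+1}$ be the group of mapping classes of $S$ that become trivial in $\hat S$. These are obtained by pushing the capping disk around $\hat S$.
The twist $t_\alpha$ is central in $U$, and $\M_g$ normalizes $U$. The Birman exact sequence gives an $\M_g$-equivariant isomorphism
\begin{equation}\label{eq:birman}
U/\langle t_\alpha\rangle\cong\pi .
\end{equation}
The point of the proof is that $U$ is nilpotent modulo $\Gamma_m\I_{g+1}$, with a class bounded independently of $g$.

\begin{lemma}\label{lem:nilp}
For $g\ge2$ and $m\ge2$, we have $\Gamma_{23m}U\subset\Gamma_m\I_{g+1}$.
\end{lemma}

\begin{proof}
Write $H=H_1(\Sigma_{g+1};\Z)=\Z\beta\oplus H_1(\Sigma_g;\Z)\oplus\Z\alpha$, and give these three summands the weights $-1$, $0$ and $1$.
An element $u\in U$ fixes $\alpha$, acts trivially on $H_1(S)/\Z\alpha=H_1(\hat S)$, and preserves the intersection number with $\alpha$.
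Hence $u-1$ strictly raises the weight filtration of $H$. In particular, $\Gamma_3U$ acts trivially on $H$.

A basis monomial of an exterior power of $H$ contains each of $\alpha$ and $\beta$ at most once, so its weight is $-1$, $0$ or $1$.
Each exterior power of $H$ or $H/2H$ thus has a filtration of length $3$ with trivial action of $U$ on the quotients.
By Theorem \ref{th:johnson}, the abelianization of $\I_{g+1}$ has such a filtration of length $3+3+3+1=10$.

Now set $G=U\I_{g+1}/\Gamma_m\I_{g+1}$ and $T=\I_{g+1}/\Gamma_m\I_{g+1}$.
We have shown that $\Gamma_3G\subset T$, and then that $\Gamma_{13}G\subset[T,T]$.
So $T$ is nilpotent of class at most $m-1$, and $G/[T,T]$ is nilpotent of class at most $12$.
We apply A. Stewart's form of P. Hall's criterion \cite{St}: if a normal subgroup $T$ of $G$ has class $c$ and $G/[T,T]$ has class $d$, then $G$ has class at most $cd+(c-1)(d-1)$.
Here this bound is at most $12(m-1)+11(m-2)<23m$.
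\end{proof}

\begin{proof}[Proof of Theorem \ref{th:int}]
(i) Let $D\subset\M_{g+1}$ be the subgroup of elements that commute with $f$ modulo $\Gamma_m\I_{g+1}$. We must show that $\M_g\subset D$.
Since $\beta$ is disjoint from $\Sigma_g$, we have $t_\beta\in D$.

Let $u\in U$. As $f$ acts trivially on $\pi/\Gamma_{k+1}\pi$, the isomorphism \eqref{eq:birman} gives
$$[f,u]=v\,t_\alpha^{\,n}\qquad\text{for some } v\in\Gamma_{k+1}U \text{ and } n\in\Z.$$
By Lemma \ref{lem:nilp}, we have $v\in\Gamma_m\I_{g+1}$.
The commutator $[f,u]$ lies in $\I_{g+1}$ because $f$ does, so $t_\alpha^{\,n}$ acts trivially on homology.
As $\alpha$ is non-separating, this forces $n=0$. Hence $U\subset D$.

Let $\gamma\subset\Sigma_g$ be a non-separating simple closed curve.
Extend $e$ inside $\Sigma_g$ until it first meets $\gamma$, and let $\gamma'\subset S$ be the band sum of $\gamma$ and $\alpha$ along this arc.
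The curves $\gamma$ and $\gamma'$ are isotopic in $\hat S$, so $u=t_{\gamma'}t_\gamma^{-1}$ lies in $U$.
The curve $\beta$ is disjoint from $\gamma$ and meets $\gamma'$ exactly once. By the braid relation,
$$(t_\beta u)(\beta)=t_\beta t_{\gamma'}(\beta)=\gamma' .$$
Therefore $t_{\gamma'}=(t_\beta u)\,t_\beta\,(t_\beta u)^{-1}$ lies in $D$, and so does $t_\gamma=u^{-1}t_{\gamma'}$.
Such twists $t_\gamma$ generate $\M_g$, which proves (i).

(ii) Let $f'\in\M_{2g}$ be as in (T3). By (i), applied in genus $2g$, we have $f'f^{-1}\in\Gamma_m\I_{2g+1}$.
Extend $j$ to $\Sigma_{2g+1}$.
By (T1), the manifold $N\cs M_f=N_{(j,f')}$ is a twist of $N_{(j,f)}$ by $f'f^{-1}$.

(iii) Twisting $M_f$ by $f^{-1}$ along a parallel copy of the Heegaard surface gives back $S^3$. So $M_f\cs M_{f^{-1}}$ is $Y_m$-equivalent to $S^3$, by (ii).
By (T2), the manifold $-M_f$ is a twist of $-S^3\cong S^3$ by $f^{-1}$. So it is $Y_m$-equivalent to $M_{f^{-1}}$, again by (ii).
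The claim follows.
\end{proof}

\section{Powers of Dehn twists and signatures}\label{7}

It remains to prove Proposition \ref{prop:cong}. Throughout this section the genus is $4$, and $I$ denotes an identity matrix.

\subsection{A family of elements of the Torelli group}

Let $a_1,\dots,a_4$ and $b_1,\dots,b_4$ be the standard meridians of the handlebodies $A$ and $B$, oriented so that $\omega(a_i,b_j)=\delta_{ij}$.
For $i<j$, choose a band sum $a_{ij}$ of $a_i$ and $a_j$ that bounds a disk in $A$ and is homologous to $a_i+a_j$. Choose $b_{ij}$ likewise for $B$.
For a symmetric integral $4\times4$ matrix $u$, set
$$x(u)=\prod_{i<j}t_{a_{ij}}^{\,u_{ij}}\ \prod_{i}t_{a_i}^{\,u_{ii}-\sum_{j\ne i}u_{ij}},$$
the factors being taken in a fixed order. Define $y(u)$ in the same way from the curves $b_i$ and $b_{ij}$.
Then $x(u)$ extends over $A$, and $y(u)$ extends over $B$.

Suppose that $\det u=1$. In the basis $(a_1,\dots,a_4,b_1,\dots,b_4)$, the class $x(u)y(u^{-1})$ acts on homology by
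$$X=\begin{pmatrix}I&u\\0&I\end{pmatrix}\begin{pmatrix}I&0\\-u^{-1}&I\end{pmatrix}=\begin{pmatrix}0&u\\-u^{-1}&I\end{pmatrix}.$$
We have $X^2=X-I$, hence $X^3=-I$. Consequently
$$f_u=\big(x(u)\,y(u^{-1})\big)^3\,\iota,\qquad\text{where } \iota=\big(x(I)y(I)\big)^{-3}=\prod_i(t_{a_i}t_{b_i})^{-3},$$
belongs to $\I_4$. Note that $f_I=1$.

The class $\iota$ preserves each $b_i$ up to isotopy and orientation, so it extends over $B$.
We may thus drop the first factor $x(u)$ and the last factors $y(u^{-1})\iota$ of $f_u$ without changing the manifold:
$$M_{f_u}=M_{h_u},\qquad h_u=y(u^{-1})\,x(u)\,y(u^{-1})\,x(u)=t_{c_1}^{\,n_1(u)}\cdots t_{c_{40}}^{\,n_{40}(u)}.$$
The curves $c_i$ do not depend on $u$. Since $u^{-1}$ is the adjugate of $u$, the exponents $n_i(u)$ are polynomials in $u$ with integer coefficients.

\subsection{Linking matrices}

Place $c_1,\dots,c_{40}$ on parallel copies of the Heegaard surface, in this order from $A$ to $B$.
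Each $c_i$ bounds a disk in one of the handlebodies, so its surface framing is zero.
Twisting by $t_{c_i}^{\,n}$ is Dehn surgery on $c_i$ with coefficient $-\epsilon/n$, for a universal sign $\epsilon$.
Equivalently, it is integral surgery on $c_i$ with framing $0$ and on a meridian of $c_i$ with framing $\epsilon n$. This second description is also valid for $n=0$.

Hence $M_{f_u}$ is obtained by integral surgery on a link $L$ with $80$ components that does not depend on $u$, with linking matrix
$$\Lambda(u)=\begin{pmatrix}\Lambda_0&I\\ I&\epsilon\diag(n_i(u))\end{pmatrix},$$
where $\Lambda_0$ is the linking matrix of the $c_i$.
This matrix is unimodular, as $M_{f_u}$ is a homology sphere.
The same polynomial formula defines $\Lambda(u)$ for real symmetric $u$ of determinant $1$.

\begin{lemma}\label{lem:sign}
We have $\sign\Lambda(I)=8\epsilon$, and $\sign\Lambda(u)=-8\epsilon$ for every negative definite $u$ of determinant $1$.
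\end{lemma}

\begin{proof}
First let $u=\eta I$ with $\eta=\pm1$, and put $\delta=\epsilon\eta$.
The curves $a_{ij}$ and $b_{ij}$ have exponent $0$.
Each of them spans, with its meridian, a unimodular plane of signature $0$, which splits off without changing the form on the other components.
The $16$ remaining curves have exponent $\eta$.
If $\Lambda_1$ denotes their linking matrix, then splitting off their meridians gives
$$\sign\Lambda(\eta I)=16\delta+\sign(\Lambda_1-\delta I).$$

Curves on different handles do not link, so $\Lambda_1$ is a sum of four blocks.
The $i$th block comes from four curves, which are copies of $b_i,a_i,b_i,a_i$ in this order from $A$ to $B$.
A copy of $a_i$ links a copy of $b_i$ once if the latter is closer to $A$, and does not link it otherwise. Two copies of the same curve do not link.
So the linked pairs are $\{1,2\}$, $\{1,4\}$ and $\{3,4\}$.
Up to changing the signs of basis vectors, the block is therefore the adjacency matrix of a path with four vertices.
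Its eigenvalues are $\pm\frac{\sqrt5+1}2$ and $\pm\frac{\sqrt5-1}2$, so after subtracting $\delta I$ its signature is $-2\delta$.
Thus $\sign\Lambda(\eta I)=16\delta-8\delta=8\epsilon\eta$.

Every negative definite $u$ of determinant $1$ is of the form $-ww^T$ with $w\in SL_4(\R)$.
The polynomial $\det\Lambda(-ww^T)^2-1$ in $w$ vanishes on $SL_4(\Z)$, hence on $SL_4(\R)$ by Zariski density.
So $\Lambda(-ww^T)$ is never singular. As $SL_4(\R)$ is connected, its signature equals that of $\Lambda(-I)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cong}}

The last ingredient is that the two components of Lemma \ref{lem:sign} cannot be told apart by congruences.

\begin{lemma}\label{lem:quat}
For every $n\ge2$, there is a negative definite symmetric integral $4\times4$ matrix $u$ with $\det u=1$ and $u\equiv I\pmod n$.
\end{lemma}

\begin{proof}
By Lagrange's four square theorem, there is a quaternion with integer coefficients and norm $n-1$.
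The matrix $w_0$ of left multiplication by it satisfies $w_0w_0^T=(n-1)I$ and $\det w_0=(n-1)^2\equiv1\pmod n$.
The reduction map $SL_4(\Z)\to SL_4(\Z/n)$ is onto, so there is $w\in SL_4(\Z)$ with $w\equiv w_0\pmod n$.
Take $u=-ww^T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cong}]
Let $u$ be given by Lemma \ref{lem:quat}, for an integer $n$ to be specified.
Then $u^{-1}\equiv I\pmod n$ as well. So $f_u$ and $f_I=1$ are the same word in Dehn twists, with exponents that are congruent modulo $n$.
If $n$ is a multiple of the order of $GL(E/rE)$, it follows that $\rho(f_u)\equiv1\pmod r$.

Now apply Lemma \ref{lem:framing} to the link $L$, with the framings $\nu(u)$ and $\nu(I)$ that give $M_{f_u}$ and $M_{f_I}=S^3$.
By Lemma \ref{lem:sign}, the two signatures differ by $16$. Since $z_k(S^3)=0$, subtracting the two formulas gives
$$z_k(M_{f_u})=R\big(\nu(u),\Lambda(u)^{-1}\big)-R\big(\nu(I),\Lambda(I)^{-1}\big)\pm\theta .$$
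The matrices $\Lambda(u)$ and $\Lambda(I)$ are unimodular and congruent modulo $n$, so their inverses are integral and congruent modulo $n$.
The polynomial $R$ is thus evaluated at two integral points that are congruent modulo $n$.
As $R$ has rational coefficients and does not depend on $n$, the difference of the two values lies in $C$ when $n$ is sufficiently divisible.
For such an $n$, the element $f=f_u$ has both required properties.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGRT} D. Bar-Natan, S. Garoufalidis, L. Rozansky, D.P. Thurston, \emph{The {\AA}rhus integral of rational homology 3-spheres I, II, III}, Selecta Math. \textbf{8} (2002), 315--339 and 341--371; \textbf{10} (2004), 305--324.

\bibitem{BL} D. Bar-Natan, R. Lawrence, \emph{A rational surgery formula for the LMO invariant}, Israel J. Math. \textbf{140} (2004), 29--60.

\bibitem{De} P. Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris S\'er. A \textbf{287} (1978), 203--208.

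\bibitem{Fa} Q. Faes, \emph{Triviality of the $J_4$-equivalence among homology 3-spheres}, Trans. Amer. Math. Soc. \textbf{375} (2022), 6597--6620.

\bibitem{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FNW} M. Felder, F. Naef, T. Willwacher, \emph{Stable cohomology of graph complexes}, Selecta Math. \textbf{29} (2023).

\bibitem{Fo} E. Formanek, \emph{Conjugate separability in polycyclic groups}, J. Algebra \textbf{42} (1976), 1--10.

\bibitem{GGP} S. Garoufalidis, M. Goussarov, M. Polyak, \emph{Calculus of clovers and finite type invariants of 3-manifolds}, Geom. Topol. \textbf{5} (2001), 75--108.

\bibitem{Ha1} K. Habiro, \emph{Claspers and finite type invariants of links}, Geom. Topol. \textbf{4} (2000), 1--83.

\bibitem{Ha2} K. Habiro, \emph{A unified Witten--Reshetikhin--Turaev invariant for integral homology spheres}, Invent. Math. \textbf{171} (2008), 1--81.

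\bibitem{Hain1} R. Hain, \emph{Completions of mapping class groups and the cycle $C-C^-$}, Contemp. Math. \textbf{150} (1993), 75--105.

\bibitem{Hain2} R. Hain, \emph{Infinitesimal presentations of the Torelli groups}, J. Amer. Math. Soc. \textbf{10} (1997), 597--651.

\bibitem{Jo1} D. Johnson, \emph{The structure of the Torelli group I: a finite set of generators for $\mathcal I$}, Ann. of Math. \textbf{118} (1983), 423--442.

\bibitem{Jo3} D. Johnson, \emph{The structure of the Torelli group III: the abelianization of $\mathcal I$}, Topology \textbf{24} (1985), 127--144.

\bibitem{Ku} Y. Kuno, \emph{Around the Andreadakis--Johnson filtration}, arXiv:2608.26934.

\bibitem{KRW} A. Kupers, O. Randal-Williams, \emph{On the Torelli Lie algebra}, Forum Math. Pi \textbf{11} (2023), e13.

\bibitem{Le} T.T.Q. Le, \emph{An invariant of integral homology 3-spheres which is universal for all finite type invariants}, Amer. Math. Soc. Transl. Ser. 2 \textbf{179} (1997), 75--100.

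\bibitem{LMO} T.T.Q. Le, J. Murakami, T. Ohtsuki, \emph{On a universal perturbative invariant of 3-manifolds}, Topology \textbf{37} (1998), 539--574.

\bibitem{Ma} G. Massuyeau, \emph{Finite-type invariants of 3-manifolds and the dimension subgroup problem}, J. London Math. Soc. \textbf{75} (2007), 791--811.

\bibitem{MM} G. Massuyeau, J.-B. Meilhan, \emph{Equivalence relations for homology cylinders and the core of the Casson invariant}, Trans. Amer. Math. Soc. \textbf{365} (2013), 5431--5502.

\bibitem{Mo1} S. Morita, \emph{Casson's invariant for homology 3-spheres and characteristic classes of surface bundles I}, Topology \textbf{28} (1989), 305--323.

\bibitem{Mo2} S. Morita, \emph{On the structure of the Torelli group and the Casson invariant}, Topology \textbf{30} (1991), 603--621.

\bibitem{Mu} H. Murakami, \emph{Quantum $SO(3)$-invariants dominate the $SU(2)$-invariant of Casson and Walker}, Math. Proc. Cambridge Philos. Soc. \textbf{117} (1995), 237--249.

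\bibitem{NW} F. Naef, T. Willwacher, \emph{The Johnson homomorphism, embedding calculus and graph complexes}, arXiv:2602.09915.

\bibitem{Oh} T. Ohtsuki, \emph{The perturbative $SO(3)$ invariant of rational homology 3-spheres recovers from the LMO invariant}, Topology \textbf{39} (2000), 1103--1135.

\bibitem{Pi} W. Pitsch, \emph{Integral homology 3-spheres and the Johnson filtration}, Trans. Amer. Math. Soc. \textbf{360} (2008), 2825--2847.

\bibitem{PR} W. Pitsch, R. Riba, \emph{Finite type invariants in low degrees and the Johnson filtration}, preprint (2023).

\bibitem{Ra} M.S. Raghunathan, \emph{On the congruence subgroup problem II}, Invent. Math. \textbf{85} (1986), 73--117.

\bibitem{Se} D. Segal, \emph{Polycyclic groups}, Cambridge Tracts in Mathematics \textbf{82}, Cambridge University Press, 1983.

\bibitem{St} A.G.R. Stewart, \emph{On the class of certain nilpotent groups}, Proc. Roy. Soc. London Ser. A \textbf{292} (1966), 374--379.

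\end{thebibliography}
\end{document}
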